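\documentclass[12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[top=1.15in, bottom=1.15in, left=1.2in, right=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\kN}{\mathscr{N}}
\newcommand{\sA}{\mathcal{A}}
\newcommand{\sL}{\mathcal{L}}
\newcommand{\sM}{\mathcal{M}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\ep}{\varepsilon}
\newcommand{\sP}{\mathsf{P}}
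\newcommand{\sQ}{\mathsf{Q}}
\newcommand{\sG}{\mathsf{G}}
\newcommand{\Aff}{\operatorname{Aff}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\ip}[2]{\langle #1, #2\rangle}

\begin{document}

\title[Superrigidity in Murray-von Neumann algebras]{Superrigidity and the Jordan-Chevalley-Dunford decomposition in Murray-von Neumann algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{46L10, 47L60, 22E40, 58E20}

\begin{abstract}
Let $\Gamma$ be a lattice of higher rank, such as $SL_n(\Z)$ with $n \ge 3$, and let $\kN$ be a von Neumann algebra with a faithful normal tracial state. We show that \textbf{every} homomorphism from $\Gamma$ to the invertible group of $\kN$ is similar, through an affiliated operator, to a commuting product of two representations. One is unitary. The other is an algebraic representation of the ambient Lie group in a finite-dimensional subalgebra of $\kN$. The decomposition is canonical, and needs no hypothesis of irreducibility, reductivity or slow growth. This extends the archimedean superrigidity theorem of Margulis from matrix algebras to type $II_1$ von Neumann algebras. It follows that all such representations are completely reducible, and that every operator in their range has a Jordan-Chevalley-Dunford decomposition. In each type $II_1$ algebra there are examples for which no bounded similarity will do.
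\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

An invertible complex matrix factors uniquely into three commuting matrices: one similar to a unitary, one similar to a positive matrix, and one unipotent. This multiplicative form of the Jordan-Chevalley decomposition separates the bounded part of the matrix from the part that makes its powers grow. For a group of matrices, the separation can rarely be carried out for all elements at once. The superrigidity theorem of Margulis (see \cite{Margulis}, \cite{FM}) says that it can for a lattice $\Gamma$ in a Lie group $G$ of higher rank. Every finite-dimensional representation of $\Gamma$ is the product of a representation of $G$ and a bounded representation that commutes with it.

One would like to know how much of this structure survives when $M_n(\C)$ is replaced by a finite von Neumann algebra $\kN$. With bounded similarities there are obstructions already for one operator: Dykema and Krishnaswamy-Usha \cite{DK} showed that the circular operator is not spectral in the sense of Dunford. Nayak and Shekhawat \cite{NS} argued that similarities should instead be taken from the Murray-von Neumann algebra $\Aff(\kN)$ of affiliated operators. They obtained a Jordan-Chevalley-Dunford decomposition there when $\kN$ is of type $I$, and conjectured one in type $II_1$. Their proof glues together decompositions of matrices, a method that has no counterpart in a $II_1$ factor.

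In this article, we show that with unbounded similarities the theorem of Margulis holds in type $II_1$. Let $\pi$ be any homomorphism from a higher rank lattice $\Gamma \subseteq G$ to the invertible group of $\kN$. Our main result, Theorem \ref{thm:main}, gives
\[
\pi(\gamma) = S^{-1} \rho(\gamma)\, u(\gamma)\, S \qquad (\gamma \in \Gamma).
\]
Here $\rho$ is an algebraic representation of $G$ in a \emph{finite-dimensional} $*$-subalgebra of $\kN$, $u$ is a unitary representation commuting with $\rho$, and $S \in \Aff(\kN)$ is positive with $\log S \in L^2(\kN)$. The factors $S^{-1}\rho S$ and $S^{-1}uS$ are determined by $\pi$.

We make no claim about arbitrary single operators. For the operators $\pi(\gamma)$, however, Corollary \ref{cor:JCD} provides a decomposition of the kind sought in \cite{NS}, and shows that their Brown measures lie on finitely many circles. Corollary \ref{cor:reducible} shows that $\pi$ is completely reducible. In Proposition \ref{prop:unbounded} we see that affiliated operators cannot be avoided in any type $II_1$ algebra. The unitary factor $u$ is governed by the operator-algebraic superrigidity theorem of Bekka \cite{Bekka}. Together, the two theorems describe all representations of $SL_3(\Z)$ by invertible elements of $\kN$ (see Remark \ref{rem:Bekka}).

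The closest earlier results concern matrix-valued functions. They are Zimmer's cocycle superrigidity theorem \cite{Zimmer}, its refinement by Fisher and Margulis \cite{FM}, and the harmonic map approach to it of Fisher and Hitchman \cite{FH}. For general $\kN$, Vasilescu and Zsid\'o \cite{VZ} proved that uniformly bounded groups are similar to unitary groups. Strong property (T) (see \cite{dlS}) controls representations of sufficiently small exponential growth. Superrigidity theorems with infinite-dimensional targets of non-positive curvature are known for targets of finite rank \cite{Duchesne}, and for lattices in products under a hypothesis that prevents escape to infinity \cite{Monod}. The positive cone of a $II_1$ factor has non-positive curvature (see \cite{BHL}). But its rank is infinite, and escape to infinity is precisely what has to be excluded.

We follow the harmonic map method of Corlette \cite{Corlette}, Mok, Siu and Yeung \cite{MSY}, and Jost and Yau \cite{JY}. A version of their Bochner inequality is proved in \S\ref{sec:metrics}. In \S\ref{sec:existence} we solve a perturbed harmonic equation, in the manner of Uhlenbeck and Yau \cite{UY}. For matrices, if the solutions diverge as the perturbation is removed, one finds an invariant subspace and argues by induction on the dimension. Continuous dimension allows no such induction. The new ingredient is an a priori bound on the solutions, proved in \S\ref{sec:bound}. A convexity inequality lets us discard the part of the algebra where the derivative of a solution is large. On the remaining part, the derivative is a sum of commutators, up to an error controlled by the Bochner inequality.

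\section{Preliminaries}

In this section, we fix our conventions and collect the facts about operators and Lie groups that will be needed.

\subsection{Notations}
Throughout, $\kN$ is a von Neumann algebra with a faithful normal tracial state $\tau$, and $GL(\kN)$ is its invertible group. We write $T^{-*}$ for $(T^{-1})^*$, and $\{A,B\}$ for $AB+BA$. Sums and products in $\Aff(\kN)$ are the strong ones. The $\mathfrak m$-topology of \cite{NS} is here the topology of convergence in measure, in which $\Aff(\kN)$ is a complete topological $*$-algebra \cite{Nelson}. Continuous functions of self-adjoint operators preserve convergence in measure \cite{Tikhonov}. In particular, if positive invertible operators $T_n$ converge together with their inverses, then so do $T_n^{\pm 1/2}$ and $\log T_n = \log(1+T_n) - \log(1+T_n^{-1})$.

\begin{definition}[see \cite{NS}]
An operator in $\Aff(\kN)$ is \emph{$\mathfrak u$-scalar-type} if it is similar in $\Aff(\kN)$ to a normal operator. A \emph{Jordan-Chevalley-Dunford decomposition} of $A$ is an expression $A = D+N$ in $\Aff(\kN)$, where $DN = ND$, $D$ is $\mathfrak u$-scalar-type, and $|N^k|^{1/k} \to 0$ in measure.
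\end{definition}

\subsection{Functions of self-adjoint operators}
Let $h$ be a self-adjoint element of a tracial von Neumann algebra. The left and right multiplications $L_h, R_h$ are commuting self-adjoint operators on $L^2$, and $\ad h = L_h - R_h$. Let $\varphi$ be a smooth real function, with divided difference $\varphi^{[1]}$. The derivations $\partial$ that we use are sums of directional derivatives and inner derivations, and they obey the Daletskii-Krein formula
\begin{equation}\label{eq:DK}
\partial \varphi(h) = \varphi^{[1]}(L_h,R_h)\,\partial h, \qquad\text{so that}\qquad \|\partial\varphi(h)\|_2 \le \|\varphi'\|_\infty \|\partial h\|_2 .
\end{equation}
If $\varphi$ is convex, then the trace of $\varphi(h)$ is a convex function of $h$, with gradient $\varphi'(h)$.

We denote by $\sP_h$ and $\sQ_h$ the functions $x/\sinh x$ and $x \coth x$ of the operator $\ad h$. Two classical Fourier integrals give
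\begin{equation}\label{eq:PQ}
\sP_h = \int_{\R} e^{it \ad h}\, \frac{\pi\,dt}{4\cosh^2(\pi t/2)}, \qquad
\sQ_h = 1 + \int_{\R} \big(1 - \cos(t \ad h)\big) \frac{\pi\,dt}{4\sinh^2(\pi t/2)} .
\end{equation}
The first measure is a probability measure, and $e^{it\ad h}$ is conjugation by a unitary.

\subsection{Lattices of higher rank}
Let $G$ be the group of real points of a simply connected semisimple algebraic group over $\R$, each of whose simple factors has real rank at least two. Let $\Gamma$ be an irreducible lattice in $G$, not necessarily cocompact. We call such a group a \emph{higher rank lattice}. The basic example is $SL_n(\Z) \subseteq SL_n(\R)$, $n \ge 3$.

Fix a Cartan decomposition $\fg = \fk \oplus \fp$, with maximal compact subgroup $K$. The groups $G$ and $K$ are connected, and $\fk = [\fp,\fp]$. Let $e_1, \ldots, e_d$ be a basis of $\fp$ that is orthonormal for the Killing form. The formula for the Ricci curvature of $G/K$ reads
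\begin{equation}\label{eq:Ricci}
\textstyle\sum_i [[e_i,X],e_i] = -\tfrac12 X \qquad (X \in \fp).
\end{equation}
We write $\|g\|$ for the Hilbert-Schmidt norm of $\Ad g$ in the inner product given by the Cartan decomposition.

\begin{thm}[Lubotzky-Mozes-Raghunathan \cite{LMR}]\label{thm:LMR}
The word length of $\gamma \in \Gamma$, relative to a fixed finite symmetric generating set, is at most $C(1+\log\|\gamma\|)$.
\end{thm}

\begin{lem}\label{lem:ell}
Let $A_1, \ldots, A_r$ be a basis of the subspace $(\ad \fk)|_{\fp}$ of $\mathfrak{so}(\fp)$, orthonormal for the Hilbert-Schmidt inner product. There is $\ell < \frac12$ such that $-\sum_a A_a \otimes A_a \le \ell$ on $\fp \otimes \fp$.
\end{lem}
\begin{proof}
Let $\ell$ be the maximum of $\|A\|_{\mathrm{op}}^2$ over the Hilbert-Schmidt unit sphere of $(\ad\fk)|_\fp$. Every weight $\lambda$ of $\fk$ on $\fp_\C$ satisfies $|\lambda|^2 \le \ell$. The Casimir operator has eigenvalue $c_\lambda = \ip{\lambda}{\lambda+2\delta}$ on the module $V_\lambda$ of highest weight $\lambda$, where $\delta$ is the half-sum of the positive roots. So $-\sum_a A_a \otimes A_a$ acts on $V_\nu \subseteq V_\lambda \otimes V_{\lambda'}$ by $\frac12(c_\nu - c_\lambda - c_{\lambda'})$. As $c_\nu \le c_{\lambda+\lambda'}$, this is at most $\ip{\lambda}{\lambda'} \le \ell$.

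The non-zero eigenvalues of a real skew matrix occur in pairs. Hence $\ell < \frac12$ unless some $W \in \fk$ acts on $\fp$ with rank two. Suppose that it does. After scaling, there are orthonormal $X, Y \in \fp$ with $[W,X] = Y$ and $[W,Y] = -X$, and $W$ annihilates $\{X,Y\}^\perp$. Let $\fa \subseteq \fp$ be a maximal abelian subspace containing $X$, and put $\fa' = \fa \cap X^\perp$. Invariance of the Killing form gives $Y \perp \fa$. Thus $W$ commutes with $\fa'$, and so does $Y = [W,X]$. The element $k = \exp(\pi W)$ acts on $\fa$ as the reflection in $\fa'$.

Let $\alpha$ be a restricted root that does not vanish on $\fa'$. The space $\fp \cap (\fg_\alpha + \fg_{-\alpha})$ is orthogonal to the centralizer of $\fa'$, hence to $X$ and $Y$. It is therefore fixed by $k$, and $k\alpha = \pm\alpha$. Restricting to $\fa'$ shows that $k\alpha = \alpha$, that is, $\alpha(X) = 0$. So every root vanishes on $\fa'$ or on $X$. The root system then has a component of rank one, contrary to our hypothesis.
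\end{proof}

\begin{definition}
An \emph{algebraic representation} of $G$ in $\kN$ is a continuous homomorphism $\rho$ from $G$ to the invertible group of a finite-dimensional unital $*$-subalgebra of $\kN$, such that $\rho(K)$ consists of unitaries and $\rho(\exp\fp)$ of positive operators.
\end{definition}

Since the algebraic group is simply connected, such a $\rho$ is rational. It takes semisimple elements to diagonalizable ones, and unipotent elements to unipotent ones.

\begin{lem}\label{lem:triple}
Let $X \mapsto y_X$ be a linear map from $\fp$ to the self-adjoint part of $\kN$ such that $[[y_X,y_Y],y_Z] = y_{[[X,Y],Z]}$. Then there is an algebraic representation $\rho$ with $\rho(\exp X) = e^{-y_X}$ for $X \in \fp$.
\end{lem}
\begin{proof}
If $\sum_a [X_a,Y_a] = 0$, then the skew-adjoint operator $T = \sum_a [y_{X_a},y_{Y_a}]$ commutes with every $y_Z$. Hence $\tau(T^2) = 0$, and $T = 0$. So $X \mapsto -y_X$ and $[X,Y] \mapsto [y_X,y_Y]$ define a linear map on $\fg$. It is a Lie homomorphism, by the hypothesis and the Jacobi identity. Its complexification sends the compact form $\fk + i\fp$ to bounded skew-adjoint operators, and so defines a norm-continuous unitary representation of the simply connected compact group. The weights are bounded, so only finitely many isotypic components occur. Thus the $y_X$ generate a finite-dimensional $*$-algebra, in which the Lie homomorphism integrates to the simply connected complexification of $G$.
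\end{proof}

\section{Equivariant metrics and the Bochner inequality}\label{sec:metrics}

From now on, we fix a homomorphism $\pi : \Gamma \to GL(\kN)$. A constant is called \emph{uniform} if it depends only on $G$, $\Gamma$, and an upper bound for the norms of the images of the generators. In this section, we set up a differential calculus attached to $\pi$. Elements of $\fg$ act on functions on $G$ as left-invariant vector fields, and smoothness refers to the norm of $\kN$.

\subsection{Sections and metrics}
\begin{definition}
A \emph{section} is a map $f : G \to \kN$ with $f(\gamma g) = \pi(\gamma) f(g) \pi(\gamma)^{-1}$. A \emph{metric} is a smooth map $H$ from $G$ to the positive elements of $GL(\kN)$ with
\[
H(\gamma g k) = \pi(\gamma)^{-*} H(g)\, \pi(\gamma)^{-1} \qquad (\gamma \in \Gamma,\ g \in G,\ k \in K).
\]
\end{definition}

Given a metric $H$, a section $f$ and $X \in \fg$, we put
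\begin{gather*}
f^\dagger = H^{-1} f^* H, \qquad \|f\| = \sup_G \|H^{1/2} f H^{-1/2}\|, \\
\theta_X = \tfrac12 H^{-1} XH, \qquad \nabla_X f = Xf + [\theta_X, f].
\end{gather*}
Then $\theta_X$ is a section, $\theta_X^\dagger = \theta_X$, and $\theta_X = 0$ for $X \in \fk$. The derivation $\nabla_X$ commutes with $\dagger$. Adjoints, positivity and norms of sections always refer to the metric under discussion.

\begin{lem}\label{lem:H1}
There is a metric $H_1$ for which each $\theta_X$, and each iterated left-invariant derivative of $\theta_X$, is bounded by a uniform constant.
\end{lem}
\begin{proof}
Let $w(g) = \|g\|^{-2m}$, and set
\[
H_1(g) = \sum_{\gamma \in \Gamma} w(\gamma^{-1}g)\, \pi(\gamma)^{-*}\pi(\gamma)^{-1}.
\]
By Theorem \ref{thm:LMR}, the series converges locally uniformly in norm once $m$ exceeds a uniform constant. Its sum is a metric. For every product $U$ of elements of $\fg$ we have $|Uw| \le C_U w$, and hence $-C_U H_1 \le UH_1 \le C_U H_1$. This says that $\|H_1^{-1}UH_1\| \le C_U$. The derivatives of $\theta_X$ are polynomials in such sections.
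\end{proof}

Let $\sA$ be the algebra of smooth sections that are bounded for $H_1$, together with all their left-invariant derivatives. We call $H$ \emph{admissible} if $H_1^{-1}H$ is an invertible element of $\sA$. For such an $H$, the algebra $\sA$ contains each $\theta_X$ and is stable under $\dagger$ and $\nabla_X$. By Duhamel's formula, it is also stable under smooth functions of self-adjoint elements. Using the invariant probability measure on $\Gamma\backslash G$, we define
\[
\tr f = \int_{\Gamma\backslash G} \tau(f(g))\,dg, \qquad \ip{f}{f'} = \tr(f^\dagger f'), \qquad \|f\|_2 = \ip{f}{f}^{1/2}.
\]
If $\Omega$ is a fundamental domain, then $f \mapsto H^{1/2}fH^{-1/2}$ is a trace-preserving $*$-embedding of $\sA$ in $L^\infty(\Omega)\,\overline{\otimes}\,\kN$. Invariance of the measure gives $\tr \nabla_X f = 0$, so we may integrate by parts. Inner products of tuples are summed over all indices.

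We write $\theta_i, \nabla_i$ for $\theta_{e_i}, \nabla_{e_i}$, and $\theta, \nabla$ for the corresponding $d$-tuples. The following notation is used throughout:
\[
F_{ij} = [\theta_i,\theta_j], \qquad Z = \sum_i \theta_i^2, \qquad \mu = \sum_i \nabla_i\theta_i, \qquad \beta^2 = \sum_{i,j}\|\nabla_i\theta_j\|_2^2 .
\]
The sections $Z$ and $\mu$ are $K$-invariant. The Maurer-Cartan equation for $H^{-1}dH$ gives
\begin{equation}\label{eq:structure}
\nabla_X\theta_Y - \nabla_Y\theta_X = \theta_{[X,Y]}, \qquad [\nabla_X,\nabla_Y] = \nabla_{[X,Y]} - \ad[\theta_X,\theta_Y].
\end{equation}
In particular, $\nabla_i\theta_j = \nabla_j\theta_i$. We call a linear family of sections $(v_X)_{X\in\fp}$ \emph{equivariant} if $Wv_X = v_{[W,X]}$ for $W \in \fk$. The family $\theta$ is an example. For a $K$-invariant section $f$ and an equivariant family $v$, we have
\begin{equation}\label{eq:commute}
[\nabla_i,\nabla_j]f = -[F_{ij},f], \qquad [\nabla_i,\nabla_j]v_k = v_{[[e_i,e_j],e_k]} - [F_{ij},v_k].
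\end{equation}

\subsection{Comparing two metrics}
\begin{lem}\label{lem:two}
Let $H^\circ$ and $H$ be admissible, and write $H = H^\circ e^{2h}$ with $h = \frac12\log((H^\circ)^{-1}H)$. Let $\theta^\circ$ belong to $H^\circ$, and put $\vartheta_X = e^{-h}\theta_X^\circ e^{h}$. Then
\begin{equation}\label{eq:dh}
\nabla_X h = \sQ_h\theta_X - \sP_h\vartheta_X .
\end{equation}
The $\vartheta_i$ are self-adjoint for $H$. If $\sum_i(\theta_i^\circ)^2 \le b$ for $H^\circ$, then $\sum_i\vartheta_i^2 \le b$ for $H$.
\end{lem}
\begin{proof}
The section $h$ is self-adjoint for both metrics, and $f \mapsto e^{-h}fe^{h}$ carries the involution of $H^\circ$ to that of $H$. This proves the last two assertions. With $x = \ad h$, the formula for the derivative of an exponential gives
\[
\theta_X = e^{-2x}\theta_X^\circ + \frac{1-e^{-2x}}{2x}\,Xh .
\]
Solving for $Xh$ and using $\nabla_X h = Xh - x\theta_X$, we get (\ref{eq:dh}).
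\end{proof}

Let $H$ depend on a parameter $t$, with $H^\circ$ fixed. We may treat $\partial_t$ as one more vector field, and put $u = \frac12H^{-1}\partial_tH$ and $\nabla_t = \partial_t + \ad u$. Then (\ref{eq:structure}) and (\ref{eq:dh}) give
\begin{equation}\label{eq:variation}
\nabla_t\theta_i = \nabla_iu, \qquad \nabla_t\mu = -\sL u, \qquad \nabla_th = \sQ_hu,
\end{equation}
where $\sL = -\sum_i\nabla_i^2 + \sum_i(\ad\theta_i)^2$.

These computations are pointwise, so they also apply to a path in $\kN$. For positive $T, T' \in GL(\kN)$, let $\dist(T,T') = \frac12\|\log(T^{-1/2}T'T^{-1/2})\|_{L^2(\kN)}$. The next lemma records two standard features of this distance (cf.\ \cite{BHL}). We write $|f|_2 = \tau(f^\dagger f)^{1/2}$ for the pointwise $L^2$-norm.

\begin{lem}\label{lem:chord}
Let $H(t)$, $0 \le t \le 1$, be a smooth path of positive elements of $GL(\kN)$. Put $u = \frac12H^{-1}\partial_tH$ and $h = \frac12\log(H(0)^{-1}H)$. Then
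\[
|h(1)|_2 \le \int_0^1|u|_2\,dt, \qquad |h(1)-u(1)|_2 \le \int_0^1|\nabla_tu|_2\,dt .
\]
Moreover, $\dist$ satisfies the triangle inequality.
\end{lem}
\begin{proof}
Since $\nabla_th = \sQ_hu$ and $\sQ_hh = h$, we have $\partial_t|h|_2^2 = 2\tau(hu)$. This gives the first inequality, also for piecewise smooth paths. Concatenating two paths of the form $Te^{2tu}$ yields the triangle inequality. For $v = h - tu$ and $t>0$, we have $\nabla_tv = -t^{-1}(\sQ_h-1)v - t\nabla_tu$. As $\sQ_h \ge 1$, it follows that $\partial_t|v|_2^2 \le 2|v|_2|\nabla_tu|_2$.
\end{proof}

\subsection{The Bochner inequality}
The inequality below is a form of Matsushima's formula, in the non-linear version of \cite{MSY} and \cite{JY}. We give a proof that applies to operator coefficients.

\begin{prop}\label{prop:Bochner}
For every admissible metric, $(1-2\ell)\beta^2 \le \|\mu\|_2^2$.
\end{prop}
\begin{proof}
Let $B_{ij} = \nabla_i\theta_j$. This is a symmetric tensor with values in a real Hilbert space. For a real skew $d \times d$ matrix $A$, put
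\[
q(A) = \ip{(A\otimes A)B}{B} = \sum A_{ij}A_{lk}\ip{B_{jk}}{B_{il}} = \sum A_{ij}A_{kl}\ip{\nabla_i\nabla_j\theta_k}{\theta_l}.
\]
Suppose that $A$ is orthogonal to $(\ad\fk)|_\fp$, which means that $\sum A_{ij}[e_i,e_j] = 0$. By (\ref{eq:structure}), $\sum A_{ij}\nabla_i\nabla_j = -\ad T$, where $T = \frac12\sum A_{ij}F_{ij}$ is skew-adjoint. Hence $q(A) = -2\tr(T^2) \ge 0$.

The sum of $q$ over an orthonormal basis of $\mathfrak{so}(\fp)$ is $\frac12(\|\mu\|_2^2-\beta^2)$. Take a basis that extends $A_1,\ldots,A_r$. By Lemma \ref{lem:ell} and the preceding paragraph, the sum is at least $-\ell\beta^2$.
\end{proof}

\section{The perturbed harmonic equation}\label{sec:existence}

Let $\mu_1$ be the section $\mu$ of the metric $H_1$. We fix the reference metric $H^\circ = H_1e^{-2\mu_1}$, and a uniform constant $b$ with $\sum_i(\theta_i^\circ)^2 \le b$. From here on, $h$ and $\vartheta$ are as in Lemma \ref{lem:two}. In this section, we solve the equation
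\begin{equation}\label{eq:main}
\mu = \ep h
\end{equation}
for $0 < \ep \le 1$. By the choice of $H^\circ$, the metric $H_1$ solves it for $\ep = 1$. We use the continuity method of \cite{UY}. As no compactness is available, we give the details.

The $K$-invariant sections are functions on $G/K$, and $\Delta = \sum_ie_i^2$ acts on them as the Laplace-Beltrami operator. Fix $0 < \alpha < 1$. Let $C^{m,\alpha}$ be the Banach algebra of $K$-invariant sections $f$ such that $H_1(g)^{1/2}f(\cdot)H_1(g)^{-1/2}$ has bounded $C^{m,\alpha}$-norm on the unit ball around $gK$, uniformly in $g$. The algebra $C^m$ is defined likewise. By Lemma \ref{lem:H1}, the values of $H_1$ at points a distance $r$ apart are comparable up to a factor $e^{Cr}$. So the scalar interior estimates, applied after composing with linear functionals on $\kN$, give
\begin{equation}\label{eq:Schauder}
\|f\|_{1,\alpha} \le C(\|\Delta f\|_0+\|f\|_0), \qquad \|f\|_{m+2,\alpha} \le C_m(\|\Delta f\|_{m,\alpha}+\|f\|_0),
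\end{equation}
along with the corresponding regularity statements. The Gaussian bounds for the heat kernel and its gradient absorb the factor $e^{Cr}$. Hence $(\lambda-\Delta)^{-1} = \int_0^\infty e^{-\lambda t}e^{t\Delta}dt$ maps $C^0$ to $C^1$ for large $\lambda$, with norm tending to $0$ as $\lambda\to\infty$.

\begin{lem}\label{lem:linear}
Let $H$ be admissible, let $\ep,\lambda > 0$, and put $\sM = \sL+\ep(\sQ_h-1)$.
\begin{itemize}
\item[(i)] For self-adjoint $f \in \sA$, we have $\sM(f^2) \le \{f,\sM f\}$.
\item[(ii)] If $f \in C^{2,\alpha}$ is self-adjoint, $c \in \R$, and $(\sM+\lambda)f \le c$, then $f \le c/\lambda$.
\item[(iii)] The operator $\sM+\lambda : C^{2,\alpha}\to C^{0,\alpha}$ is invertible.
\end{itemize}
\end{lem}
\begin{proof}
By (\ref{eq:PQ}), $\sM$ is a positive combination of two kinds of maps. The first is $-\partial^2$, where $\partial$ is one of the $*$-derivations $\nabla_j$, $i\ad\theta_j$. The second is $f \mapsto f-f'$, where $f' = e^{ith}fe^{-ith}$.

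(i) We have $-\partial^2(f^2) = \{f,-\partial^2f\}-2(\partial f)^2$, and $f^2-f'^2 = \{f,f-f'\}-(f-f')^2$.

(ii) Let $\varphi$ be smooth and non-decreasing, and vanish exactly on $(-\infty,c/\lambda]$. By (\ref{eq:DK}), $\ip{\partial\varphi(f)}{\partial f} \ge 0$. By convexity of the trace of a primitive of $\varphi$, also $\ip{\varphi(f)}{f-f'} \ge 0$. Thus $\ip{\varphi(f)}{\sM f} \ge 0$, and the hypothesis gives $\tr\big(\varphi(f)(\lambda f-c)\big) \le 0$. Hence $\varphi(f) = 0$.

(iii) The operator $\sM+\Delta$ has order one, with smooth bounded coefficients. For large $\lambda$, a Neumann series and (\ref{eq:Schauder}) show that $\sM+\lambda$ is onto. For all $\lambda > 0$, part (ii) gives $\lambda\|f\| \le \|(\sM+\lambda)f\|$ on self-adjoint $f$. Since $\sM$ commutes with $\dagger$, it follows from (\ref{eq:Schauder}) and interpolation that $\sM+\lambda$ is bounded below, locally uniformly in $\lambda$. The method of continuity now applies.
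\end{proof}

\begin{prop}\label{prop:exist}
For each $\ep \in (0,1]$, there is an admissible metric $H_\ep$ satisfying \textup{(\ref{eq:main})}.
\end{prop}
\begin{proof}
The expression $e^{h}(\mu-\ep h)e^{-h}$ is a smooth function of $\ep$ and of the $H^\circ$-self-adjoint element $h \in C^{2,\alpha}$. Its values are $H^\circ$-self-adjoint elements of $C^{0,\alpha}$. By (\ref{eq:variation}), its derivative in $h$ at a zero is $-(\sM+\ep)$, up to composition with isomorphisms. By Lemma \ref{lem:linear} and the implicit function theorem, a smooth curve of solutions passes through each solution. In terms of $e^{2h}$, equation (\ref{eq:main}) expresses $\Delta e^{2h}$ as a polynomial in $h$, $e^{\pm2h}$ and the first derivatives of $e^{2h}$, with coefficients in $\sA$. So, by (\ref{eq:Schauder}), solutions are admissible, and bounds on $\|h\|$ and $\|Z\|$ yield bounds in every $C^{m,\alpha}$.

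Suppose that the curve through $H_1$ is defined on $(\ep_0,1]$, with $\ep_0 > 0$. We show that it extends past $\ep_0$. In the rest of this proof, constants may depend on $\ep_0$. Differentiating (\ref{eq:main}) shows that $u = \frac12H^{-1}\partial_\ep H$ satisfies
\begin{equation}\label{eq:ode}
(\sM+\ep)u = -h .
\end{equation}
Hence $\|u\| \le \|h\|/\ep$. Since $\pm\partial_\ep H \le 2\|u\|H$ in $\kN$, Gr\"onwall's inequality bounds $\|h\|$, and with it $\|\mu\|$.

Next we bound $Z$. By (\ref{eq:Ricci}), (\ref{eq:commute}) and the symmetry of $\nabla_i\theta_j$, we have the Eells-Sampson formula $\sL\theta_j = \frac12\theta_j-\nabla_j\mu$. With (\ref{eq:dh}) and (\ref{eq:main}), it becomes $\sM\theta_j = (\frac12-\ep)\theta_j+\ep\sP_h\vartheta_j$. By Lemma \ref{lem:linear}-(i),
\[
\sM Z \le 2Z+C .
\]
Put $V = e^{-2h} = H^{-1}H^\circ$ and $V_i = H^{-1}e_iH^\circ$. These sections are self-adjoint and bounded, and $V$ is bounded below. We have $\nabla_iV = V_i-\{\theta_i,V\}$ and $\nabla_iV_i = H^{-1}e_i^2H^\circ-\{\theta_i,V_i\}$. Since $V$ commutes with $h$,
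\[
\sM V = \sL V = -4\sum_i\theta_iV\theta_i+2\sum_i\{\theta_i,V_i\}+\{\mu,V\}-H^{-1}\Delta H^\circ \le -cZ+C
\]
for some $c > 0$. Therefore $(\sM+1)(Z+3c^{-1}V) \le C$, and Lemma \ref{lem:linear}-(ii) bounds $Z$.

Thus $h$ stays bounded in every $C^{m,\alpha}$. By (\ref{eq:ode}) and (\ref{eq:Schauder}), $\partial_\ep h$ stays bounded in $C^{2,\alpha}$. So $h$ converges in $C^{2,\alpha}$ as $\ep\downarrow\ep_0$, and the curve extends.
\end{proof}

\section{A uniform bound for the solutions}\label{sec:bound}

The operator norm estimates of \S\ref{sec:existence} degenerate as $\ep\to0$. In this section, we show that $\|h\|_2$ nevertheless stays bounded. No estimate here is allowed to depend on the operator norm of $\theta$.

\subsection{The truncated derivative}
Fix smooth, non-increasing, compactly supported functions $\chi_0,\chi_1,\chi_2,\chi_3 : [0,\infty)\to[0,1]$. We require that $\chi_0 = 1$ on $[0,b]$, that $\chi_0 = 0$ on $[b+1,\infty)$, and that each of the others equals $1$ on the support of its predecessor. We also require that $\chi_2 = 1$ on $[0,\Lambda]$, for a uniform constant $\Lambda$ chosen in the next proof. For an admissible metric, put
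\[
p_m = \chi_m(Z), \qquad \phi_X = \tfrac12\{p_0,\theta_X\}, \qquad \phi_X' = p_2\phi_Xp_2, \qquad F_{ij}' = p_3F_{ij}p_3 .
\]
For a $d$-tuple $y$ of self-adjoint sections, let $\mathbf D(y) \in M_{d+1}(\sA)$ be the matrix whose $(i,0)$ and $(0,i)$ entries are $y_i$, for $1 \le i \le d$, and whose other entries vanish.

\begin{prop}\label{prop:key}
There is a uniform constant $C$ such that, for every admissible metric,
\begin{itemize}
\item[(i)] $\big\|[F_{ij}',\phi_k']-\phi'_{[[e_i,e_j],e_k]}\big\|_2 \le C\beta$ for all $i,j,k$;
\item[(ii)] $|\ip{\phi}{\nabla f}| \le C\beta\big(\|\nabla f\|_2+\|[\theta,f]\|_2\big)$ for all $f \in \sA$.
\end{itemize}
\end{prop}
\begin{proof}
We use two notions for elements of $\sA$ built from the metric. In both, the constants must be uniform, and in particular independent of the metric.

Call $a$ \emph{tame} if $\|a\| \le C$ and $\|\partial a\|_2 \le C\|\partial\theta\|_2$ whenever $\partial$ is some $\nabla_j$ or an inner derivation of $\sA$. Tame elements are closed under sums, products and adjoints, and they satisfy $\|\nabla a\|_2 \le C\beta$. Let $\kappa$ be a fixed smooth function on $[0,\infty)$ which, for large $z$, equals $0$ or equals $1/z$. Then $\kappa(t^2)$ and $t\kappa(t^2)$ are bounded Lipschitz functions of $t$. Applied to $\mathbf D(\theta)$, they give matrices having $\kappa(Z)$ and $\theta_i\kappa(Z)$ as entries. By (\ref{eq:DK}), these entries are tame. In particular, $p_m$, $\phi_j$, $\phi_j'$ and $p_mF_{ij}p_m$ are tame.

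Call $r$ \emph{negligible}, and write $r\equiv0$, if
\[
|\tr(rf)| \le C\beta\big(\|\nabla f\|_2+\beta\|f\|\big) \qquad\text{for all } f \in \sA .
\]
We have three rules.
\begin{itemize}
\item[(a)] A negligible element stays negligible when multiplied on either side by a tame one. This follows from the Leibniz rule.
\item[(b)] If $\|\nabla v\|_2 \le C\beta$, then $[\nabla_i,\nabla_j]v\equiv0$. This follows on integrating by parts.
\item[(c)] If $r$ is both tame and negligible, then $\|r\|_2 \le C\beta$. This follows on taking $f = r^\dagger$.
\end{itemize}
By (b), (\ref{eq:commute}) and (\ref{eq:Ricci}),
\begin{equation}\label{eq:negl}
[F_{ij},p_m]\equiv0, \qquad \sum_i[F_{ij},\theta_i]\equiv-\tfrac12\theta_j, \qquad [F_{ij},\phi_k']\equiv\phi'_{[[e_i,e_j],e_k]} .
\end{equation}

(i) Since $\phi_k' = p_3^2\phi_k'$, rule (a) and (\ref{eq:negl}) give $F_{ij}\phi_k'\equiv F_{ij}'\phi_k'$. Likewise, $\phi_k'F_{ij}\equiv\phi_k'F_{ij}'$. So the element in (i) is negligible. It is also tame, and (c) applies.

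(ii) We first show that $Y_j = (1-p_2)\theta_jp_0$ is small. By (\ref{eq:negl}),
\[
Z\theta_j = \theta_jZ+\sum_i\{\theta_i,F_{ij}\} \equiv \theta_j(Z-\tfrac12)+2\sum_i\theta_iF_{ij} .
\]
Let $\kappa(z) = (1-\chi_2(z))/z$. Multiply on the left by $\kappa(Z)$, and on the right by $p_0$. Since $\kappa(Z)\theta_i$ is tame and $F_{ij}p_0 = F_{ij}p_0p_1\equiv p_0(p_1F_{ij}p_1)$, we obtain
\[
Y_j \equiv \kappa(Z)\theta_jp_0\cdot(Z-\tfrac12)p_1+2\sum_i\kappa(Z)\theta_ip_0\cdot p_1F_{ij}p_1 .
\]
Both sides are tame, so by (c) they differ by at most $C\beta$ in $L^2$. Now $\|\kappa(Z)\theta_ip_0\|_2 \le \Lambda^{-1}\|Y_i\|_2$. The operator norms of $(Z-\frac12)p_1$ and $p_1F_{ij}p_1$ have bounds that depend only on $\chi_1$. Thus
\[
\sum_j\|Y_j\|_2 \le C\beta+C_1\Lambda^{-1}\sum_j\|Y_j\|_2 ,
\]
where $C_1$ does not depend on $\Lambda$. We choose $\Lambda \ge 2C_1$. Then $\|Y_j\|_2 \le C\beta$. As $\phi_j-\phi_j' = \frac12(Y_j+Y_j^\dagger)$, part (i) and (\ref{eq:Ricci}) give
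\begin{equation}\label{eq:commutators}
\Big\|\phi_j+2\sum_i[F_{ij}',\phi_i']\Big\|_2 \le C\beta .
\end{equation}
Finally, for tame $a,a'$, integration by parts gives
\[
\tr\big([a,a']\nabla_jf\big) = -\tr\big((\nabla_ja)[a',f]\big)+\tr\big((\nabla_ja')[a,f]\big).
\]
The right side has modulus at most $C\beta\|[\theta,f]\|_2$. Together with (\ref{eq:commutators}), this proves (ii).
\end{proof}

\subsection{Convergence of the solutions}
Let $\psi(z) = \int_0^z(1-\chi_0)$. For a $d$-tuple $y$ of self-adjoint sections, put $\Psi(y) = \tr\psi\big(\sum_iy_i^2\big)$.

\begin{thm}\label{thm:bound}
There is a uniform constant $C$ such that the metrics $H_\ep$ satisfy
\[
\|h\|_2 \le C, \qquad \beta \le C\ep, \qquad \Psi(\theta) \le C\ep .
\]
Moreover, $\int_{\Gamma\backslash G}\dist(H_\ep,H_{\ep'})^2\,dg\to0$ as $\ep,\ep'\to0$.
\end{thm}
\begin{proof}
We begin by estimating the derivatives of $h$. Let $\varphi(t) = \int_0^t\sqrt{1+s^2}\,ds$ and $\sG = \varphi^{[1]}(L_h,R_h)$. We have
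\[
\max\{1,|s-t|/4\} \le \varphi^{[1]}(s,t) \le 1+|s|+|t| .
\]
So, as commuting operators on $L^2$, $0 \le \sP_h \le 1 \le \sQ_h \le 5\sG$ and $|\ad h| \le \sQ_h$. By (\ref{eq:main}), (\ref{eq:DK}) and (\ref{eq:dh}),
\[
0 \le \ep\ip{h}{\varphi(h)} = -\ip{\theta}{\sG\nabla h} = \ip{\theta}{\sG\sP_h\vartheta}-\ip{\theta}{\sG\sQ_h\theta}.
\]
The Cauchy-Schwarz inequality now gives $\ip{\theta}{\sG\sQ_h\theta} \le \ip{\vartheta}{\sG\vartheta} \le b(1+2\|h\|_2)$. Hence $\|\sQ_h\theta\|_2^2 \le 5b(1+2\|h\|_2)$, and
\begin{equation}\label{eq:Dh}
\|\nabla h\|_2+\|[\theta,h]\|_2 \le C(1+\|h\|_2)^{1/2}.
\end{equation}

Next we discard the large part of $\theta$. The function $t\mapsto\psi(t^2)$ is convex, and $\Psi(y)$ is half the (unnormalized) trace of $\psi(\mathbf D(y)^2)$. So $\Psi$ is convex. Its gradient at $\theta$ is $2(\theta-\phi)$, whence
\[
2\ip{\theta-\phi}{\theta-y} \ge \Psi(\theta)-\Psi(y) \qquad\text{for every } y .
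\]
For $y = e^{ith}\theta e^{-ith}$, the right side vanishes. By (\ref{eq:PQ}), it follows that $\ip{\theta-\phi}{(\sQ_h-1)\theta} \ge 0$. For $y = \sP_h\vartheta$, convexity and (\ref{eq:PQ}) give $\Psi(y) \le \Psi(\vartheta)$, and $\Psi(\vartheta) = 0$ since $\sum_i\vartheta_i^2 \le b$. Adding the two inequalities and using (\ref{eq:dh}), we get $2\ip{\theta-\phi}{\nabla h} \ge \Psi(\theta)$. Since $\ip{\theta}{\nabla h} = -\ip{\mu}{h} = -\ep\|h\|_2^2$, this reads
\[
\ep\|h\|_2^2+\tfrac12\Psi(\theta) \le -\ip{\phi}{\nabla h}.
\]
By Proposition \ref{prop:Bochner}, $\beta \le C\ep\|h\|_2$. Thus Proposition \ref{prop:key}-(ii) and (\ref{eq:Dh}) give
\[
\ep\|h\|_2^2+\tfrac12\Psi(\theta) \le C\ep\|h\|_2(1+\|h\|_2)^{1/2}.
\]
Dividing by $\ep$ bounds $\|h\|_2$, and the other two estimates follow.

The last assertion is the usual argument for resolvents of a convex functional. Put $J_\ep(H) = \|\theta\|_2^2+\ep\|h\|_2^2$. Along a path $He^{2tu}$, formulas (\ref{eq:variation}) give
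\[
\partial_tJ_\ep = 2\ip{\ep h-\mu}{u}, \qquad \partial_t^2J_\ep = 2\ip{(\sL+\ep\sQ_h)u}{u} \ge 2\ep\|u\|_2^2 .
\]
Let $\ep' < \ep$, and write $H_{\ep'} = H_\ep e^{2u}$. Then $J_\ep(H_{\ep'}) \ge J_\ep(H_\ep)+\ep\|u\|_2^2$ and $J_{\ep'}(H_\ep) \ge J_{\ep'}(H_{\ep'})$. Adding these, we find
\[
\int_{\Gamma\backslash G}\dist(H_\ep,H_{\ep'})^2\,dg = \|u\|_2^2 \le \|h_{\ep'}\|_2^2-\|h_\ep\|_2^2 .
\]
So $\|h_\ep\|_2^2$ increases as $\ep\downarrow0$. Being bounded, it converges.
\end{proof}

\section{Superrigidity and the Jordan-Chevalley-Dunford decomposition}

In this section, we let $\ep\to0$ inside $\Aff(\kN)$, and draw the consequences. By a \emph{standard pair} $(\rho,u)$, we mean an algebraic representation $\rho$ of $G$ in $\kN$, together with a unitary representation $u$ of $\Gamma$ in $\kN$ whose range commutes with $\rho(G)$.

\begin{lem}\label{lem:intertwine}
Let $(\rho,u)$ and $(\rho',u')$ be standard pairs. Suppose that $T \in \Aff(\kN)$ satisfies $\rho(\gamma)u(\gamma)T = T\rho'(\gamma)u'(\gamma)$ for all $\gamma \in \Gamma$. Then $\rho(g)T = T\rho'(g)$ for all $g \in G$, and $u(\gamma)T = Tu'(\gamma)$ for all $\gamma \in \Gamma$.
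\end{lem}
\begin{proof}
The operators $\rho(g)T\rho'(g)^{-1}$ span a finite-dimensional rational $G$-module. The $\Gamma$-orbit of $T$ consists of the operators $u(\gamma)^*Tu'(\gamma)$. It is bounded in measure, and hence bounded in this module. The vectors with bounded $\Gamma$-orbit form a $\Gamma$-invariant subspace, which carries a $\Gamma$-invariant inner product. By the Borel density theorem (see \cite{Zimmer}), both are $G$-invariant. Since $G$ has no non-trivial finite-dimensional unitary representation, it fixes $T$.
\end{proof}

\begin{thm}\label{thm:main}
Let $\Gamma \subseteq G$ be a higher rank lattice, let $\kN$ be a von Neumann algebra with a faithful normal tracial state, and let $\pi : \Gamma\to GL(\kN)$ be a homomorphism.
\begin{itemize}
\item[(i)] There are a standard pair $(\rho,u)$ and a positive invertible $S \in \Aff(\kN)$ such that
\[
S\pi(\gamma)S^{-1} = \rho(\gamma)u(\gamma) \qquad (\gamma \in \Gamma).
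\]
Moreover, $\|\log S\|_{L^2(\kN)}$ is at most a uniform constant.
\item[(ii)] The homomorphisms $S^{-1}\rho(\cdot)S$ and $S^{-1}u(\cdot)S$ depend only on $\pi$. They commute with every element of $\Aff(\kN)$ that commutes with $\pi(\Gamma)$.
\end{itemize}
\end{thm}
\begin{proof}
(i) By Theorem \ref{thm:bound}, we may choose a summable sequence $\ep_n\downarrow0$ so that the metrics $H^n = H_{\ep_n}$ satisfy $\sum_n\dist(H^n(g),H^{n+1}(g)) < \infty$ for almost every $g$. At such a point, $\log H^n(g)$ is bounded in $L^2(\kN)$, so the sequences $H^n(g)^{\pm1/2}$ are bounded in measure. Also, $H^n(g)^{-1/2}H^m(g)H^n(g)^{-1/2}$ and its inverse tend to $1$ in measure as $m,n\to\infty$. Hence $H^n(g)$ converges in measure, together with its inverse, to a positive invertible $H^\infty(g) \in \Aff(\kN)$. The map $H^\infty$ has the same equivariance as the $H^n$.

Let $X \in \fp$. Lemma \ref{lem:chord}, applied to the path $H^n(g\exp((1-t)X))$, gives
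\begin{equation}\label{eq:chord}
\Big|\tfrac12\log\big(H^n(g)^{-1}H^n(g\exp X)\big)-\theta_X^n(g)\Big|_2 \le \int_0^1|\nabla_X\theta_X^n|_2(g\exp tX)\,dt .
\end{equation}
The right side has norm at most $C|X|^2\ep_n$ in $L^2(\Gamma\backslash G)$. Since $\sum_n\ep_n < \infty$, Fubini's theorem, Proposition \ref{prop:key}-(i) and Theorem \ref{thm:bound} show that almost every $g$ has the following properties:
\begin{itemize}
\item $H^n$ converges as above at $g$, and at $g\exp X$ for almost every $X$;
\item the left side of (\ref{eq:chord}) tends to $0$ for almost every $X$;
\item $\tau(\psi(Z^n(g)))\to0$, and the elements in Proposition \ref{prop:key}-(i) tend to $0$ at $g$ in the norm $|\cdot|_2$.
\end{itemize}
Fix such a $g$. Put $T = H^\infty(g)^{1/2}$, and let $y_X^n = H^n(g)^{1/2}\theta_X^n(g)H^n(g)^{-1/2}$, a self-adjoint element of $\kN$. By (\ref{eq:chord}), for almost every $X$ we have
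\begin{equation}\label{eq:y}
y_X^n\to y_X := \tfrac12\log\big(T^{-1}H^\infty(g\exp X)T^{-1}\big) \quad\text{in measure.}
\end{equation}
Since $y_X^n$ is linear in $X$, a limit $y_X$ exists for every $X$, and it is linear in $X$.

The third property gives $\psi(\sum_iy_i^2) = 0$. Hence $\sum_iy_i^2 \le b+1$, so that each $y_X$ is bounded, and $\chi_m(\sum_iy_i^2) = 1$ for all $m$. The truncations therefore disappear in the limit, and Proposition \ref{prop:key}-(i) yields
\[
[[y_i,y_j],y_k] = y_{[[e_i,e_j],e_k]} .
\]
Let $\rho$ be the algebraic representation given by Lemma \ref{lem:triple}. Put $R(g') = \rho(g')^{-*}\rho(g')^{-1}$ and $S = \rho(g)T$. The map $X\mapsto g\exp(X)K$ is a diffeomorphism onto $G/K$, so (\ref{eq:y}) says that
\[
H^\infty(g') = S^*R(g')S \qquad\text{for almost every } g' \in G .
\]

For $\gamma \in \Gamma$, define $u(\gamma) = \rho(\gamma)^{-1}S\pi(\gamma)S^{-1}$. The equivariance of $H^\infty$ gives
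\[
u(\gamma)^*R(g')u(\gamma) = R(g')
\]
for almost every $g'$, and by continuity for all $g'$. Taking $g' = 1$, we see that $u(\gamma)$ is a unitary in $\kN$. Taking $g' = \exp X$, we see that it commutes with each $y_X$, and hence with $\rho(G)$. It follows that $u$ is a homomorphism, so $(\rho,u)$ is a standard pair. After conjugating the pair by the unitary in the polar decomposition of $S$, we may replace $S$ by $|S|$.

It remains to bound $\log S$. On a fixed compact neighbourhood of $1$ in $G$, the operators $(H^\circ)^{\pm1}$ and $\rho^{\pm1}$ are bounded by uniform constants. By the bound on $\|h\|_2$ and Fatou's lemma, $g$ can be chosen in this neighbourhood with $\lim_n\dist(H^\circ(g),H^n(g))$ at most a uniform constant. This bounds $\log T$ in $L^2(\kN)$. The singular numbers of $S$ and $T$ agree up to a uniform factor, so the bound on $\log S$ follows.

(ii) Given a second decomposition $(S',\rho',u')$, apply Lemma \ref{lem:intertwine} to $SS'^{-1}$. Given $A \in \Aff(\kN)$ commuting with $\pi(\Gamma)$, apply it to $SAS^{-1}$.
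\end{proof}

In the next two corollaries, we keep the notation of Theorem \ref{thm:main}.

\begin{cor}\label{cor:JCD}
\leavevmode
\begin{itemize}
\item[(i)] Let $A = \sum_jc_j\pi(\gamma_j)$ be a finite sum, where $c_j \in \C$ and the $\gamma_j \in \Gamma$ commute. Then $A$ has a Jordan-Chevalley-Dunford decomposition $D+N$ in which $N$ is nilpotent.
\item[(ii)] For $\gamma \in \Gamma$, the Brown measure of $\pi(\gamma)$ is carried by the finitely many circles $|z| = |\lambda|$, where $\lambda$ is an eigenvalue of $\rho(\gamma)$.
\end{itemize}
\end{cor}
\begin{proof}
(i) Let $\gamma_j = s_jn_j$ be the Jordan decomposition in $G$, with $s_j$ semisimple and $n_j$ unipotent. All of these elements commute. Put
\[
D = S^{-1}\Big(\sum_jc_j\rho(s_j)u(\gamma_j)\Big)S .
\]
The $\rho(s_j)$ can be made simultaneously normal by a similarity in the finite-dimensional algebra generated by $\rho(G)$. This algebra commutes with $u(\Gamma)$, so $D$ is $\mathfrak u$-scalar-type. Further, $S(A-D)S^{-1} = \sum_jc_j\rho(s_j)(\rho(n_j)-1)u(\gamma_j)$ is a sum of commuting nilpotents, each of which commutes with $SDS^{-1}$.

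(ii) The Fuglede-Kadison determinant is multiplicative on the affiliated operators $B$ with $\tau(\log^+|B|) < \infty$ (see \cite[\S 2]{HS}), and $S^{\pm1}$ are of this kind. So $\pi(\gamma)$ has the same Brown measure as $\rho(\gamma)u(\gamma)$. The spectrum of the latter lies on the stated circles.
\end{proof}

\begin{cor}\label{cor:reducible}
Let $E \in \kN$ be a projection whose range is invariant under $\pi(\Gamma)$. Then there is an idempotent in $\Aff(\kN)$ that commutes with $\pi(\Gamma)$ and has range projection $E$.
\end{cor}
\begin{proof}
Let $(S',\rho',u')$ be a decomposition of the homomorphism $\pi'(\gamma) = \pi(\gamma)E+(1-E)$. Since $\pi(\gamma)E = E\pi'(\gamma)$, Lemma \ref{lem:intertwine} applies to $SES'^{-1}$. So the range projection $F$ of this operator is invariant under $\rho(G)$ and $u(\Gamma)$. Both sets are self-adjoint, and hence commute with $F$. The required idempotent is $S^{-1}FS$.
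\end{proof}

As in the type $I$ theory of \cite{NS}, the passage from $\kN$ to $\Aff(\kN)$ is forced.

\begin{prop}\label{prop:unbounded}
If $\kN$ is of type $II_1$, then there is a homomorphism $\pi : \Gamma\to GL(\kN)$ for which no $S \in GL(\kN)$ satisfies the identity in Theorem \textup{\ref{thm:main}-(i)}.
\end{prop}
\begin{proof}
Being finitely generated and linear, $\Gamma$ has a decreasing sequence of normal subgroups $\Gamma_n$ of finite index with trivial intersection. The type $I$ algebra $\bigoplus_n\mathscr B(\ell^2(\Gamma/\Gamma_n))$ embeds unitally and normally in $\kN$. Let $u$ be the direct sum of the left regular representations of the quotients. Let $S$ be the affiliated diagonal operator $\delta_x\mapsto2^{|x|}\delta_x$, where $|x|$ is the word length in $\Gamma/\Gamma_n$. Then $\pi(\gamma) = S^{-1}u(\gamma)S$ is bounded, with $\|\pi(\gamma)\| = 2^{|\gamma|}$. By Lemma \ref{lem:intertwine}, $\rho$ is trivial in every decomposition of $\pi$. A similarity in $GL(\kN)$ would therefore make $\pi$ uniformly bounded, which it is not.
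\end{proof}

\begin{rem}\label{rem:Bekka}
Let $n \ge 3$ be odd. Bekka \cite{Bekka} proved that every extreme tracial state of $SL_n(\Z)$ is either the regular one or factors through a congruence quotient. So $u$ is a direct sum of representations of congruence quotients and, possibly, one representation that extends to a normal embedding of the group factor. With Theorem \ref{thm:main}, this describes every homomorphism $SL_n(\Z)\to GL(\kN)$ up to similarity in $\Aff(\kN)$. It is a finite direct sum of tensor products $\rho_j\otimes u_j$, where $\rho_j$ is an irreducible rational representation of $SL_n$ and $u_j$ is of the kind just described.
\end{rem}

\begin{rem}
The proof gives two further statements. First, the hypothesis on the rank was used only in Theorem \ref{thm:LMR} and in the bound $\ell < \frac12$. The former holds for every cocompact lattice. The weights of $\fp$ give $\ell = \frac{n+1}{4n}$ for $Sp(n,1)$, and $\ell = \frac14$ for $F_{4(-20)}$. So Theorem \ref{thm:main} also holds for cocompact lattices in $Sp(n,1)$, $n \ge 2$, and in $F_{4(-20)}$.

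Second, let $\Gamma$ act on $\kN$ by trace-preserving automorphisms, implemented by unitaries $v_\gamma$ in the crossed product. Let $\pi(\gamma) = c(\gamma)v_\gamma$, for a cocycle $c : \Gamma\to GL(\kN)$. All sections and metrics above can then be taken with values in $\kN$, so that $S \in \Aff(\kN)$ and $\rho(G) \subseteq \kN$. For $\kN = M_n(L^\infty(Y))$, this is the setting of the cocycle superrigidity theorems of \cite{Zimmer} and \cite{FM}, with bounded cocycles.
\end{rem}

Our argument uses the boundedness of the operators $\pi(\gamma)$, through the constant $b$. We close with the statement that we expect to hold without it.

\medskip
\noindent\textbf{Conjecture:} Let $\pi$ be a homomorphism from $\Gamma$ to the invertible group of $\Aff(\kN)$, such that $\log|\pi(\gamma)| \in L^2(\kN)$ for all $\gamma$. Then $\pi$ is similar in $\Aff(\kN)$ to a countable direct sum of representations $\rho_j u_j$, where each $(\rho_j,u_j)$ is a standard pair in a corner of $\kN$.

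\begin{thebibliography}{LMR00}

\bibitem[Bek07]{Bekka} B.~Bekka, \emph{Operator-algebraic superrigidity for $SL_n(\Z)$, $n\ge3$}, Invent. Math. \textbf{169} (2007), 401--425.

\bibitem[BHL21]{BHL} L.~Bowen, B.~Hayes, and Y.~Lin, \emph{A multiplicative ergodic theorem for von Neumann algebra valued cocycles}, Comm. Math. Phys. \textbf{384} (2021); arXiv:2006.13293.

\bibitem[Cor92]{Corlette} K.~Corlette, \emph{Archimedean superrigidity and hyperbolic geometry}, Ann. of Math. \textbf{135} (1992), 165--182.

\bibitem[dlS19]{dlS} M.~de la Salle, \emph{Strong property (T) for higher-rank lattices}, Acta Math. \textbf{223} (2019), 151--193.

\bibitem[Duc15]{Duchesne} B.~Duchesne, \emph{Superrigidity in infinite dimension and finite rank via harmonic maps}, Groups Geom. Dyn. \textbf{9} (2015), 133--148.

\bibitem[DK21]{DK} K.~Dykema and A.~Krishnaswamy-Usha, \emph{Angles between Haagerup-Schultz projections and spectrality of operators}, J. Funct. Anal. \textbf{281} (2021); arXiv:1907.10685.

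\bibitem[FH06]{FH} D.~Fisher and T.~Hitchman, \emph{Cocycle superrigidity and harmonic maps with infinite-dimensional targets}, Int. Math. Res. Not. (2006).

\bibitem[FM03]{FM} D.~Fisher and G.~A. Margulis, \emph{Local rigidity for cocycles}, Surveys in Differential Geometry VIII, International Press, 2003, 191--234.

\bibitem[HS07]{HS} U.~Haagerup and H.~Schultz, \emph{Brown measures of unbounded operators affiliated with a finite von Neumann algebra}, Math. Scand. \textbf{100} (2007), 209--263.

\bibitem[JY93]{JY} J.~Jost and S.-T. Yau, \emph{Harmonic maps and superrigidity}, Proc. Sympos. Pure Math. \textbf{54}, Part 1, Amer. Math. Soc., 1993, 245--280.

\bibitem[LMR00]{LMR} A.~Lubotzky, S.~Mozes, and M.~S. Raghunathan, \emph{The word and Riemannian metrics on lattices of semisimple groups}, Publ. Math. IH\'ES \textbf{91} (2000), 5--53.

\bibitem[Mar91]{Margulis} G.~A. Margulis, \emph{Discrete subgroups of semisimple Lie groups}, Springer, 1991.

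\bibitem[MSY93]{MSY} N.~Mok, Y.-T. Siu, and S.-K. Yeung, \emph{Geometric superrigidity}, Invent. Math. \textbf{113} (1993), 57--83.

\bibitem[Mon06]{Monod} N.~Monod, \emph{Superrigidity for irreducible lattices and geometric splitting}, J. Amer. Math. Soc. \textbf{19} (2006), 781--814.

\bibitem[NS25]{NS} S.~Nayak and R.~Shekhawat, \emph{On the Jordan-Chevalley-Dunford decomposition of operators in type $I$ Murray-von Neumann algebras}, arXiv:2506.17227.

\bibitem[Nel74]{Nelson} E.~Nelson, \emph{Notes on non-commutative integration}, J. Funct. Anal. \textbf{15} (1974), 103--116.

\bibitem[Tik87]{Tikhonov} O.~E. Tikhonov, \emph{Continuity of operator functions in topologies connected with a trace on a von Neumann algebra}, Izv. Vyssh. Uchebn. Zaved. Mat. (1987), no.~1, 77--79.

\bibitem[UY86]{UY} K.~Uhlenbeck and S.-T. Yau, \emph{On the existence of Hermitian-Yang-Mills connections in stable vector bundles}, Comm. Pure Appl. Math. \textbf{39} (1986), S257--S293.

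\bibitem[VZ74]{VZ} F.-H. Vasilescu and L.~Zsid\'o, \emph{Uniformly bounded groups in finite $W^*$-algebras}, Acta Sci. Math. (Szeged) \textbf{36} (1974), 189--192.

\bibitem[Zim84]{Zimmer} R.~J. Zimmer, \emph{Ergodic theory and semisimple groups}, Birkh\"auser, 1984.

\end{thebibliography}

\end{document}
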